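# Generalized Sorting at the Stochastic Rate on Every Graph

Claude

*Autonomous unpublished manuscript*

## Abstract

In *generalized sorting*, the $n$ elements to be sorted are the vertices of a known graph, and only adjacent elements may be compared. Elements that are consecutive in the true order are guaranteed to be adjacent. Kuszmaul and Narayanan showed that $O(n\lg(np))$ comparisons suffice when the other edges come from the random graph $G(n,p)$. For an arbitrary graph with $m$ edges, the best known bound is $O(\min\{m,n\lg n\})$, by a recent theorem of Daliri and Mackey.

We show that the graph need not be random. We give a polynomial-time Las Vegas algorithm that sorts every graph with $O\big(\sum_v\lg(1+\deg v)\big)\le O(n\lg(1+m/n))$ comparisons in expectation. The latter bound is optimal for all $n\le m\le\binom n2$. We also extend the lower bound for random graphs to all $p\ge 3/n$, and extend the algorithm to inputs without the adjacency guarantee.

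## 1 Introduction

Forbidding comparisons has two opposite effects on sorting. The algorithm has fewer questions available, but there are also fewer orders that those questions could certify. This paper determines the net effect as a function of the number of permitted comparisons.

**Sorting along the edges of a graph.** We are given a graph $G=(V,E)$ with $n$ vertices and $m$ edges, and there is a hidden total order $\prec$ on $V$. A ***query*** to an edge reveals which endpoint comes first. The order is ***valid*** if every two consecutive vertices are adjacent, so that it traces a Hamiltonian path. The task is to recover a valid order with few queries. Huang, Kannan and Khanna [HKK11] studied two versions of the problem.

- **Arbitrary graphs.** Their bound of $\tilde O(n^{3/2})$ was followed by $\tilde O(\sqrt{mn})$ [KN21] and $\tilde O(n^{4/3})$ [BF26]. Khanna, Putterman and Song [KPS26] obtained $O(n\lg^4n)$, and Mumey [Mum26] achieved this in polynomial time. (We quote these two results from [DM26].) Daliri and Mackey [DM26] then obtained $O(n\lg n)$ expected queries, with an algorithm that enumerates orders exhaustively.
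- **Random graphs.** Here each pair outside the Hamiltonian path is an edge independently with probability $p$. Kuszmaul and Narayanan [KN21] gave an algorithm with $O(n\lg(np))$ expected queries, and a matching lower bound for $p\ge(\ln n+\ln\ln n+\omega(1))/n$.

These results leave a gap on sparse graphs. A random graph with $n\lg n$ edges can be sorted with $O(n\lg\lg n)$ queries. For an arbitrary graph of that size, none of the bounds above improves on querying every edge.

**This paper.** Our main result (Theorem 12) is a polynomial-time algorithm that is always correct and, for every graph and every valid order, makes

$$O\Big(\sum_{v\in V}\lg(1+\deg v)\Big)\le O\big(n\lg(1+m/n)\big)$$

queries in expectation. This contains the main theorem of [KN21] and removes its distributional hypothesis. It improves on $O(\min\{m,n\lg n\})$ whenever $\omega(n)\le m\le n^{1+o(1)}$. On dense graphs it lowers the best polynomial-time bound from $O(n\lg^4n)$ to $O(n\lg n)$.

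The bound $O(n\lg(1+m/n))$ is optimal throughout the range $n\le m\le\binom n2$ (Theorem 13). It is also optimal on random graphs for every $p\ge3/n$ (Theorem 14).

If the order is not valid, the same algorithm still finds the direction of every edge. It makes $O\big(nk\lg(1+\frac m{nk})\big)$ expected queries, where $k$ is the width of the resulting partial order (Theorem 15).

**Other related work.** Lu, Ren, Sun and Zhang [LRSZ21] showed that, given guesses for all edge directions of which $w$ are wrong, one can sort with $O(n\lg n+w)$ queries. Our last phase is a degree-sensitive version of their certificate method. Jiang, Wang, Zhang and Zhang [JWZZ24] treated inputs of width $k$ and obtained $\tilde O(nk+n^{3/2})$ queries. The work closest to ours is [DM26], and Section 2 specifies what we take from it.

### 1.1 Roadmap

Section 2 explains the ideas. Section 3 describes and analyzes the algorithm. Section 4 proves the lower bounds, and Section 5 drops the validity assumption. Appendix A gives pseudocode for the outer routines.

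## 2 Technical Overview

**The setup.** As in [KPS26, DM26], we first guess a direction for every edge and then repair the guesses. Write $d\approx m/n$. Repair costs $O(n\lg d)$ queries plus one for each wrong guess. We therefore want to reach $O(n\lg d)$ wrong guesses with $O(n\lg d)$ queries.

**One cut.** The basic operation spends $O(n)$ queries to find a small set of edges that contains most of the wrong guesses. Say a guess $u\prec v$ has head $v$. A head is heavy if many of its guesses are wrong, and light otherwise.

To recognize heavy heads, we learn an approximate order on a small random set of vertices. Each head is then compared with one of its highest neighbors in that set.

For light heads, we sample some wrong guesses and sweep through their heads from low to high. A head with many unplaced neighbors places those that precede it. Only a few heads ever place anything, so the resulting ranking has a short description. At a light head, every sampled wrong guess comes from one of the highest-ranked neighbors. Because the description is short, the same is true of most unsampled wrong guesses.

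**Combining cuts.** A cut reduces the number of wrong guesses per vertex, outside the small set, from $t$ to $t^{1-\Omega(1)}$. Driving $t$ down to a constant each time the edge set is halved would be too expensive. However, a cut made at a large value of $t$ can shrink a sufficiently dense edge set by a factor $t^{\Omega(1)}$, so such cuts are needed only rarely. A binary recursion exploits this and uses $O(\lg d)$ cuts in total.

**What is borrowed and what is new.** Cuts based on monitors, landmarks and random references come from [DM26], as does the idea of running cuts at several scales. They credit the landmark rule to [Mum26]. Their cut requires $d$ to exceed a power of $\lg n$, and it orders the sampled heads by repeatedly testing average-rank proposals.

We instead sample so sparsely that every edge between the sampled endpoints can be queried. A single topological sort then orders the heads. We also change the monitor test so that it works when a constant fraction of the guesses are wrong. The resulting cut runs in polynomial time, applies at every density, and has no dependence on $\lg n$.

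## 3 Generalized Sorting on Arbitrary Graphs

### 3.1 Algorithm Design

**Conventions and notation.** An ***arc*** $(u,v)$ is an edge with a guessed direction, from its *tail* $u$ to its *head* $v$. It is ***right*** if $u\prec v$ and ***wrong*** otherwise. Arcs may form cycles. We write $w(F)$ for the number of wrong arcs in a set $F$.

An ***$\alpha$-sample*** of a set includes each element independently with probability $\alpha$. The ***height*** of a vertex in an acyclic digraph is the length of a longest path ending there. Ties are broken by a fixed rule, every call uses fresh randomness, and a biased coin flip counts as one step.

The ***width*** $k$ of the input is the largest size of a set of vertices no two of which are joined by a directed path in the true orientation of $G$. The order is valid exactly when $k=1$. We carry $k$ through the analysis for use in Section 5.

Let $C\ge 1$ be the absolute constant of Lemma 8. Let $t_0$ be a constant that is sufficiently large in terms of $C$, and put $t_j=t_0^{2^j}$. We make no attempt to optimize constants.

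The routines Cut, Sift and Filter below take an arc set $F$ and return a subset $K$, without changing any guess. Arcs in $K$ are ***kept***, and the others are ***released***.

**Making initial guesses.** Guess$(F)$ queries a $\min\{1,16C^2n/|F|\}$-sample of $F$ and computes heights in the digraph of answers. It directs every edge of $F$ toward the endpoint of greater height.

**Making one cut.** Cut$(F,h,r)$ has real parameters $h\ge2$ and $1\le r\le h$. If $|F|\le nh^{16}$, it returns $\emptyset$. Otherwise it sets

$$d=\lceil |F|/n\rceil,\qquad \tau=\frac dr,\qquad g=\lceil h^5\rceil,\qquad \alpha=\frac1{dgr},\qquad \beta=\frac1{dh^{12}}.$$

Note that $d>h^{16}$ and $|F|\le nd\le2|F|$.

For the duration of the call, split each vertex into as few copies as possible, each incident to at most $d$ arcs of $F$. This leaves at most $n+2|F|/d\le3n$ vertices. The copies of a vertex take its place in $\prec$, in an arbitrary order.

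Let $\Gamma(v)$ be the set of tails of arcs into $v$, and let $w_v$ be the number of those arcs that are wrong. Call $v$ ***heavy*** if $w_v>\tau$ and ***light*** otherwise. The algorithm does not know which vertices are heavy.

*Step 1: flagging.*

1. Take a $(2g/\tau)$-sample $M$ of the vertices, called ***monitors***.
2. Query an $\alpha$-sample of $F$. For each wrong arc $e$ found, with head $v$, query all arcs from monitors into $v$. This reveals
$$D_e=\{(x,y): x,y\in M\cap\Gamma(v),\ x\prec v\prec y\}.$$
3. Compute the heights of the monitors in the union of these sets $D_e$.
4. For each $v$ with $|M\cap\Gamma(v)|\ge g$, choose uniformly one of the $g$ highest monitors in $\Gamma(v)$ and query its arc into $v$. If the arc is wrong, ***flag*** $v$.

Let $K_1$ be the set of arcs with flagged heads, and let $F'=F\setminus K_1$.

*Step 2: sweeping.*

1. Query a $\beta$-sample of $F'$. The wrong arcs found are the ***records***.
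2. Query every arc of $F'$ that goes from the tail of a record to the head of a record.
3. List the distinct heads of records so that $v$ comes before $a$ whenever, for some $u$, the arc $(u,v)$ is a record and $(u,a)$ is a right arc. Such a list exists because each of these constraints has $v\prec u\prec a$.
4. Let $U$ be the set of all vertices, and go through the list. At a head $a$ with $|\Gamma(a)\cap U|>2\tau$, query all arcs from $U$ into $a$. If at most $\tau$ of them are wrong, call $a$ a ***landmark*** and delete the tails of the right ones from $U$. In every other case leave $U$ unchanged.

Let $a_1,a_2,\ldots$ be the landmarks in order. Define

$$\phi(u)=\min\{i:(u,a_i)\text{ is a right arc of }F'\},\tag{1}$$

with $\min\emptyset=\infty$. The algorithm knows $\phi(u)$, since it is the index of the landmark that deleted $u$. The ***depth*** of an arc $(u,v)\in F'$ is

$$|\{u'\in\Gamma(v):\phi(u')\ge\phi(u)\}|.$$

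Let $K_2$ be the set of arcs of $F'$ with depth at most $8\tau$. Cut returns $K_1\cup K_2$.

**Repeating cuts.** Sift$(F,t,r)$ makes 41 calls to Cut, indexed by $i=0,\ldots,40$. Call $i$ has parameters $h_i=t^{(0.95)^i/17}$ and $r$. The first call receives $F$, and each later call receives the arcs released by the previous one. Sift returns the union of the kept sets.

Filter$_0(F)$ returns $\emptyset$. For $j\ge1$, Filter$_j(F)$ performs the following update twice and then returns $F$:

$$K\gets\mathrm{Sift}(F,t_j,t_j^{1/136}),\qquad F\gets K\cup\mathrm{Filter}_{j-1}(F\setminus K).$$

**Predicting all edges.** Predict$(V,E)$ starts with $F=E$. Let $J\ge1$ be least with $t_J\ge m/n$. For $j=J,J-1,\ldots,2$, it runs the following ***stage***.

1. Set $F^*=F$. Repeat $\lceil\lg t_j\rceil$ times: run Guess$(F^*)$, then replace $F^*$ by Sift$(F^*,t_j,4C)$. Every edge of $F$ retains its most recent guess.
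2. Repeat 200 times: replace $F$ by Filter$_{j-2}(F)$. The guesses on arcs that leave $F$ are final.

After the stages, Predict queries the edges still in $F$ and gives them their true directions.

**Repairing the guesses.** Repair maintains a set $A$ of ***settled*** vertices, initially empty, and an integer $\kappa$, initially $1$. The true direction of every arc into a settled vertex will be known. Hence the algorithm knows the reachability order $\le_A$ of the true orientation of $G[A]$.

A set is ***narrow*** if it is contained in $A$ and has no $\le_A$-antichain of size $\kappa+1$.

At the start, each vertex $v$ lists the tails of its incoming arcs in a uniformly random order and sets $Y_v=\emptyset$. In each ***round***, every unsettled $v$ does the following for as long as $Y_v$ is narrow and its list is nonempty.

1. Remove the next vertex $u$ from the list.
2. If $u\in A$ and $u\le_Ay$ for some $y\in Y_v$, infer that $(u,v)$ is right. Otherwise query it.
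3. If $(u,v)$ is right, add $u$ to $Y_v$.

At the end of the round, every unsettled $v$ with an empty list and a narrow $Y_v$ becomes settled. If there is no such vertex, $\kappa$ increases by one. Repair stops when $A=V$.

**The full algorithm.** For $i\ge0$, let $V_i=\{v:1+\deg v\ge2^{2^i}\}$, and let $E_i$ be the set of edges that lie inside $V_i$ but not inside $V_{i+1}$. The sets $E_i$ partition $E$. DegreeSort runs Predict$(V_i,E_i)$ for each nonempty $E_i$, with $|V_i|$ and $|E_i|$ in the roles of $n$ and $m$. It then runs Repair on $G$.

### 3.2 Algorithm Correctness

Correctness depends only on Repair. Let $I_v$ be the set of tails of right arcs into $v$. A subset of a narrow set is narrow. A narrow set also stays narrow in later rounds, because $A$, $\le_A$ and $\kappa$ only grow.

**Proposition 1.** *For any guesses, Repair finds the true direction of every edge within $n+k$ rounds, and $\kappa\le k$ throughout. The sequence of states $(A,\kappa)$ does not depend on the random lists.*

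*Proof.* An inference uses $u\preceq y\prec v$, so it is correct. A vertex is settled only after its whole list has been read. Thus all arcs into settled vertices are known.

An unsettled $v$ becomes settled in a given round exactly when $I_v$ is narrow in that round. Indeed, if $I_v$ is narrow then so is every $Y_v\subseteq I_v$, and the list is read to the end. Conversely, $Y_v=I_v$ once the list is empty. This criterion does not involve the random lists.

Now suppose that $\kappa=k$, and let $v$ be the $\prec$-first unsettled vertex. Every vertex before $v$ is in $A$. This includes $I_v$ and every vertex on a true directed path between two members of $I_v$. So $\le_A$ agrees with true reachability on $I_v$, and $I_v$ is narrow. Hence $\kappa$ never exceeds $k$. Every round settles a vertex or increases $\kappa$, which bounds the number of rounds. ∎

For a valid order, the edge directions determine $\prec$.

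The running time is polynomial. Narrowness can be tested by bipartite matching, using Dilworth's theorem. Each run of Predict makes $O(2^J)=O(\lg n)$ calls to Guess and Cut, and these need only sampling, sorting, and longest paths in acyclic digraphs.

### 3.3 Analyzing the Query Complexity

The graph and the hidden order are fixed throughout this subsection. We begin with an instance of the standard leave-one-out sampling argument (see [GW01]).

**Lemma 2.** *Let $(D_e)_{e\in B}$ be digraphs on a vertex set $M$ whose union is acyclic. For $S\subseteq B$, let $\lambda_S$ be the height function of $\bigcup_{e\in S}D_e$. Say that $S$ violates $e$ if $\lambda_S(x)\ge\lambda_S(y)$ for some $(x,y)\in D_e$. Then an $\alpha$-sample of $B$ violates at most $|M|/\alpha$ elements in expectation.*

*Proof.* Fix $S$. For each vertex of positive height, choose an element of $S$ that supplies the last arc of a longest path to that vertex. The chosen set $S_0$ has size at most $|M|$, and induction on height gives $\lambda_{S_0}=\lambda_S$. If $e\in S\setminus S_0$, then $\lambda_{S\setminus\{e\}}=\lambda_S$, so $S\setminus\{e\}$ does not violate $e$. For an $\alpha$-sample $S$ this gives

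$$|M|\ge\sum_e\Pr[e\in S\text{ and }S\setminus\{e\}\text{ violates }e]=\alpha\sum_e\Pr[S\setminus\{e\}\text{ violates }e].$$

Finally, if $S$ violates $e$, then $e\notin S$, so $S\setminus\{e\}$ violates $e$. ∎

Take $D_e$ to be the true direction of the edge $e$. The lemma shows that Guess$(F)$ leaves at most $|F|/(16C^2)$ wrong arcs in expectation. (If its sampling rate is $1$, it leaves none.) It makes $O(n)$ expected queries.

We next analyze a call to Cut with $|F|>nh^{16}$. Write $w=w(F)$, and let $w_H$ be the number of wrong arcs whose heads are heavy and unflagged.

**Lemma 3.** *Step 1 makes at most $6n$ expected queries. Moreover,*

$$\mathbb E|K_1|\le2rw\qquad\text{and}\qquad\mathbb E\,w_H\le\frac{2w}{h^5}+24nh^{12}.$$

*Proof.* In expectation, the sample costs $\alpha|F|\le n$ queries, and the arcs from monitors cost at most $\alpha w\cdot d\cdot2g/\tau=2w/d\le2n$. The final tests cost at most $3n$.

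Let $W_v$ be the number of wrong arcs from monitors into $v$. It is binomial with mean $\mu_v=2gw_v/\tau$. Given the monitors and their heights, $v$ is flagged with probability at most $W_v/g$. Therefore $\mathbb E|K_1|\le d\sum_v\mu_v/g=2rw$.

If $v$ is heavy, then $\mu_v>2g$, and Chebyshev's inequality gives $\Pr[W_v<g]\le4/\mu_v\le2/g$.

Now condition on $M$ and apply Lemma 2 with $B$ the set of all wrong arcs, defining $D_e$ by the formula in Step 1. Suppose that a wrong arc $e$ with head $v$ is not violated and that $W_v\ge g$. Every monitor in $\Gamma(v)$ that follows $v$ is then strictly higher than every one that precedes $v$. So the $g$ highest all follow $v$, and $v$ is flagged. It follows that

$$\mathbb E\,w_H\le\frac{2w}g+\frac{\mathbb E|M|}\alpha\le\frac{2w}g+6ng^2r^2.$$

The claim follows from $h^5\le g\le2h^5$ and $r\le h$. ∎

We now condition on the outcome of Step 1. The landmark sequence is then a function of the set of records. Put $\ell=\lfloor3n/\tau\rfloor$.

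**Lemma 4.** *There are at most $\ell$ landmarks, and $|K_2|\le48|F|/r$. Every record with a light head has depth at most $2\tau$.*

*Proof.* Each landmark deletes more than $\tau$ vertices from $U$, which proves the first claim.

Among any $j$ arcs with a common head, the one whose tail minimizes $\phi$ has depth at least $j$. So $K_2$ has at most $8\tau$ arcs per head, and $|K_2|\le24n\tau\le48|F|/r$.

Let $(u,v)$ be a record with $v$ light, and consider $U$ just after $v$'s turn. Either $v$ had at most $2\tau$ tails in $U$ before its turn, or it became a landmark and now has at most $\tau$. In both cases $|\Gamma(v)\cap U|\le2\tau$.

If a landmark $a$ deletes $u$, then $(u,a)$ is right, so $a$ comes after $v$ in the list. Thus $u$ is still in $U$. Every vertex already deleted has a smaller value of $\phi$ than $u$, so the depth of $(u,v)$ is at most $2\tau$. ∎

To pass from the records to all wrong arcs, we need to count the ways in which landmarks can rank a few given vertices. The next lemma generalizes the familiar fact that an acyclic orientation is determined by its indegrees.

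**Lemma 5.** *Fix a list of at most $s$ nonempty subsets of a set $T$, where $|T|\le\ell$. As the linear order on $T$ varies, the list of their minima takes at most $\binom{s+\ell}\ell\le e^{2\sqrt{s\ell}}$ values.*

*Proof.* For each $a\in T$, count the subsets whose minimum is $a$. There are at most $\binom{s+\ell}\ell$ possible vectors of counts.

Suppose two orders give the same vector, with lists of minima $(a_i)$ and $(b_i)$. Let $\sigma$ be the rank function of the first order. Then $\sum_i\sigma(a_i)=\sum_i\sigma(b_i)$, while $\sigma(a_i)\le\sigma(b_i)$ for every $i$. Hence $a_i=b_i$ for every $i$.

Finally,

$$\binom{s+\ell}\ell=\sum_j\binom sj\binom\ell j\le\sum_j\Big(\frac{(s\ell)^{j/2}}{j!}\Big)^2\le e^{2\sqrt{s\ell}}.\qquad∎$$

**Lemma 6.** *Let $X$ be the set of wrong arcs of $F'$ that have light heads and depth greater than $8\tau$. Then $\mathbb E|X|=O\big((w+nh^{17})/h\big)$.*

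*Proof.* We use double sampling [VC71]. Generate the set $S$ of records by first taking a $2\beta$-sample $Z$ of the wrong arcs of $F'$, and then a $\frac12$-sample of $Z$. Independently, take an $(h/\tau)$-sample $R$ of the vertices. The sets $Z$ and $R$ appear only in the analysis. Put

$$s=\sum_{(u,v)\in Z}\big(1+|R\cap\Gamma(v)|\big),\qquad\text{so that}\qquad\mathbb E\,s\le2\beta w(1+hr)\le4\beta wh^2.$$

Any sequence of at most $\ell$ distinct heads of arcs in $Z$ defines a function $\phi$ by (1). Its *alarm set* consists of the arcs $(u,v)\in Z$ such that $v$ is light and

$$|\{u'\in R\cap\Gamma(v):\phi(u')\ge\phi(u)\}|\ge4h.\tag{2}$$

Let $\mathcal Y$ be the family of all alarm sets. It depends only on $Z$ and $R$. An alarm set is determined by three successive choices.

1. Choose the set $T$ of vertices in the sequence. There are at most $\sum_{j\le\ell}\binom sj\le\binom{s+\ell}\ell$ options.
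2. At most $s$ vertices $x$ occur as $u$ or $u'$ in (2). For each of them, choose the first element of $\{a\in T:(x,a)\text{ is a right arc}\}$, if this set is nonempty. Lemma 5 bounds the number of joint outcomes.
3. At most $s$ comparisons $\phi(u')\ge\phi(u)$ occur in (2). Each is now either decided or asks which of two specified elements of $T$ comes first. Lemma 5 applies again.

Thus $|\mathcal Y|\le e^{6\sqrt{s\ell}}$.

Condition on $Z$ and $R$. For each fixed $Y\subseteq Z$,

$$\mathbb E\,(3/2)^{|Y\setminus S|-2|Y\cap S|}=\Big(\frac{3/2+4/9}2\Big)^{|Y|}\le1.$$

Summing over $\mathcal Y$ and using Jensen's inequality, we get

$$\mathbb E\Big[\max_{Y\in\mathcal Y}\big(|Y\setminus S|-2|Y\cap S|\big)\,\Big|\,Z,R\Big]\le\frac{\ln|\mathcal Y|}{\ln(3/2)}\le15\sqrt{s\ell}.\tag{3}$$

Let $Y^*\in\mathcal Y$ be the alarm set of the actual landmarks, and now condition on $S$ instead. This fixes $\phi$ and $X$. For each arc, the count in (2) is binomial with mean $h/\tau$ times the depth of the arc.

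- For a record with a light head, the mean is at most $2h$ by Lemma 4. By Chebyshev's inequality, (2) holds with probability at most $1/(2h)$. Hence $\mathbb E|Y^*\cap S|\le\beta w/(2h)$.
- An arc of $X$ is not a record, again by Lemma 4. It lies in $Z$ with probability $\beta/(1-\beta)\ge\beta$. Independently, its count has mean greater than $8h$, so by Chebyshev's inequality (2) holds with probability at least $1/2$. Hence $\mathbb E|Y^*\setminus S|\ge\frac\beta2\mathbb E|X|$.

Combine these bounds with (3), and use $\mathbb E\sqrt s\le\sqrt{\mathbb E\,s}$ and $\ell\le3nh/d$. This gives

$$\mathbb E|X|\le\frac{2w}h+\frac{30}\beta\sqrt{4\beta wh^2\cdot\frac{3nh}d}=\frac{2w}h+\frac{30\sqrt{12}}h\sqrt{w\cdot nh^{17}}.$$

The AM–GM inequality finishes the proof. ∎

**Proposition 7.** *There is an absolute constant $c\ge1$ such that, for every arc set $F$, the call $K=\mathrm{Cut}(F,h,r)$ satisfies*

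$$\mathbb E|K|\le c\Big(\frac{|F|}r+r\,w(F)\Big),\qquad\mathbb E\,w(F\setminus K)\le c\,\frac{w(F)+nh^{17}}h,$$

*and makes at most $c\,(n+w(F)/h^{17})$ expected queries.*

*Proof.* The case $|F|\le nh^{16}$ is immediate. Otherwise, the size bound follows from Lemmas 3 and 4. We have $w(F\setminus K)\le w_H+|X|$, so the second bound follows from Lemmas 3 and 6.

It remains to count the expected queries of Step 2. The sample costs $\beta|F|\le n$.

Consider an arc $(x,y)$ from the tail of a record to the head of a record. Either it is itself a record and has already been queried, or there are two distinct records, one with tail $x$ and one with head $y$. The latter event has probability at most $\beta^2dw_y$. Summing over arcs gives at most $\beta^2d^2w=w/h^{24}$.

At a landmark, more than half of the queries delete a vertex from $U$, so landmarks cost at most $6n$ in total. Any other head at which the sweep makes queries is heavy and unflagged, and costs at most $d$. By Lemma 3, such heads cost at most $d\beta\,\mathbb E\,w_H\le2w/h^{17}+24n$ in expectation. ∎

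These bounds are affine in $|F|$ and $w(F)$. They therefore hold, with expectations on the right, when $F$ is the random output of earlier steps. From now on we allow such random inputs.

**Lemma 8.** *Let $C=41c$. Suppose $t\ge t_0$, $1\le r\le t^{1/136}$ and $\mathbb E\,w(F)\le nt$. Then $K=\mathrm{Sift}(F,t,r)$ costs $O(n)$ expected queries, and*

$$\mathbb E|K|\le C\Big(\frac{\mathbb E|F|}r+r\,\mathbb E\,w(F)\Big),\qquad\mathbb E\,w(F\setminus K)\le nt^{1/8}.$$

*Proof.* We have $(0.95)^{41}<1/8<(0.95)^{40}$. So $h_i\ge t^{1/136}\ge\max\{2,r\}$ for $i\le40$, and all the calls have legal parameters.

By induction, the input to call $i$ has at most $nh_i^{17}$ wrong arcs in expectation. Indeed, Proposition 7 then bounds the expected number of wrong arcs that it releases by $2cnh_i^{16}\le nh_i^{16.15}=nh_{i+1}^{17}$, since $t_0$ is large. After the last call this bound is below $nt^{1/8}$.

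Each call costs at most $2cn$ expected queries. Each receives a subset of $F$, so adding the 41 size bounds gives the bound on $\mathbb E|K|$. ∎

**Lemma 9.** *Let $\rho_j=t_j^{-1/100}/4$, and suppose $\mathbb E\,w(F)\le nt_j$. Then $K=\mathrm{Filter}_j(F)$ costs $O(2^jn)$ expected queries, and*

$$\mathbb E|K|\le\rho_j\,\mathbb E|F|+nt_j^{3/2},\qquad\mathbb E\,w(F\setminus K)\le2^jnt_0.$$

*Proof.* We use induction on $j$. The case $j=0$ is immediate.

Let $j\ge1$. The set $F$ only shrinks, so Lemma 8 applies in both updates. Each recursive call receives at most $nt_j^{1/8}\le nt_{j-1}$ wrong arcs in expectation, so the inductive hypothesis applies to it.

An arc leaves $F$ only when a recursive call releases it. This gives the bound $2\cdot2^{j-1}nt_0$ on released wrong arcs. The query bounds satisfy $Q_0=0$ and $Q_j\le2Q_{j-1}+O(n)$, so $Q_j=O(2^jn)$.

If $F$ has expected size $x$ before an update, then its expected size afterward is at most

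$$\big(Ct_j^{-1/136}+\rho_{j-1}\big)x+Cnt_j^{137/136}+nt_j^{3/4}\le2\rho_{j-1}x+\tfrac12nt_j^{3/2}.$$

Here we used that $\rho_{j-1}=t_j^{-1/200}/4$ and that $t_0$ is large. Applying this twice proves the size bound, because $(2\rho_{j-1})^2=\rho_j$ and $2\rho_{j-1}\le1$. ∎

**Proposition 10.** *For every graph and every hidden order, Predict makes $O(n\lg(2+m/n))$ queries and leaves $O(n\lg(2+m/n))$ wrong arcs, both in expectation.*

*Proof.* We show by induction that stage $j$ begins with $\mathbb E|F|\le nt_j$. This holds for $j=J$.

Consider an iteration in the first part of the stage. After Guess we have $\mathbb E\,w(F^*)\le\mathbb E|F^*|/(16C^2)\le nt_j$. By Lemma 8, Sift multiplies $\mathbb E|F^*|$ by at most

$$C\Big(\frac1{4C}+\frac{4C}{16C^2}\Big)=\frac12,$$

and releases at most $nt_j^{1/8}$ wrong arcs in expectation. So the first part ends with $\mathbb E|F^*|\le n$ and

$$\mathbb E\,w(F)\le\lceil\lg t_j\rceil\,nt_j^{1/8}+n\le nt_j^{1/4}=nt_{j-2}.$$

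It costs $O(n\lg t_j)=O(2^jn)$ expected queries.

Lemma 9 now applies to all 200 calls in the second part. In expectation they cost $O(2^jn)$ queries and make $O(2^jn)$ wrong guesses final. Since $t_j=t_{j-2}^4$, they leave

$$\mathbb E|F|\le\rho_{j-2}^{200}\,nt_j+2nt_{j-2}^{3/2}\le nt_{j-2}^2=nt_{j-1}.$$

This completes the induction.

At most $nt_1=O(n)$ edges remain in expectation after the stages. Both totals are therefore $O(2^Jn)$, and $2^J=O(\lg(2+m/n))$ by the choice of $J$. ∎

The last lemma bounds the cost of Repair by backwards analysis [Sei93].

**Lemma 11.** *If $w$ guesses are wrong, then Repair makes at most $w+6k\sum_v\ln(1+\deg(v)/k)$ expected queries.*

*Proof.* Each arc is queried at most once, so wrong arcs cost at most $w$.

Fix $v$. Let $u_1,u_2,\ldots$ be the elements of $I_v$ in list order, which is uniformly random. For $Y\subseteq I_v$, let $\theta(Y)$ be the first round in which $Y$ is narrow. By Proposition 1, the function $\theta$ is finite and does not depend on the lists. The vertex $u_i$ is read in round $\theta(\{u_1,\ldots,u_{i-1}\})$.

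Condition on the set $Y=\{u_1,\ldots,u_i\}$, so that $u_i$ is uniform in $Y$. We define two subsets that depend only on $Y$.

- If $\theta(Y)>1$, let $W\subseteq Y$ witness that $Y$ is not narrow in round $\theta(Y)-1$. It is either one unsettled vertex or an antichain of size $\kappa+1\le k+1$. If $\theta(Y)=1$, let $W=\emptyset$.
- Let $W'$ be the set of $\le_A$-maximal elements of $Y$ in round $\theta(Y)$. It has size at most $k$.

If $u_i\notin W$, then $\theta(Y\setminus\{u_i\})=\theta(Y)$, so $u_i$ is read in round $\theta(Y)$. If also $u_i\notin W'$, then in that round $u_i$ lies below another element of $Y$, and its arc is inferred. So $(u_i,v)$ is queried with probability at most

$$\min\Big\{1,\frac{2k+1}i\Big\}\le\frac{6k}{3k+i}.$$

The sum over $i\le\deg v$ is at most $6k\ln(1+\deg(v)/k)$. ∎

We can now prove the main result.

**Theorem 12.** *For every graph and every valid order, DegreeSort runs in polynomial time and always returns the true order. Its expected number of queries is*

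$$O\Big(\sum_{v\in V}\lg(1+\deg v)\Big)\le O\big(n\lg(1+m/n)\big).$$

*Proof.* Section 3.2 established correctness and the running time.

Every edge of $E_i$ has an endpoint in $V_i\setminus V_{i+1}$, so $|E_i|\le2^{2^{i+1}}|V_i|$. By Proposition 10, the runs of Predict have expected totals of $O(\sum_i2^i|V_i|)$ queries and wrong arcs. Moreover,

$$\sum_i2^i|V_i|=\sum_v\ \sum_{i:\,2^i\le\lg(1+\deg v)}2^i\le2\sum_v\lg(1+\deg v).\tag{4}$$

Condition on the guesses and apply Lemma 11 with $k=1$ to obtain the first bound. The second follows from concavity of the logarithm. ∎

In the stochastic problem we have $\mathbb E\,m\le n+pn^2/2$. By concavity again, Theorem 12 gives $O(n\lg(2+np))$ expected queries. This uses neither the value of $p$ nor the independence of the edges.

## 4 Lower Bounds for Generalized Sorting

The bounds in this section hold even for algorithms that are correct only with probability $2/3$. Suppose such an algorithm makes $q$ expected queries on some input distribution, and stop it if it tries to make more than $6q$. By Markov's inequality it still succeeds with probability at least $1/2$. Fixing its random choices gives a deterministic algorithm that makes at most $6q$ queries and succeeds with probability at least $1/2$. On any one graph, that algorithm has at most $2^{6q}$ possible outputs.

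The first bound uses only standard arguments.

**Theorem 13.** *For all $3\le n\le m\le\binom n2$, some graph with $n$ vertices and at most $m$ edges requires $\Omega(n\lg(1+m/n))$ expected queries.*

*Proof.* Suppose $m\ge4n$, and let $b=\lfloor m/(2n)\rfloor$, so that $2\le b\le n/4$. Join distinct $i,j\in[n]$ when $|i-j|<2b$. This uses at most $m$ edges. Cut $[n]$ into consecutive blocks of size $b$, with possibly one shorter block. Any order obtained by permuting within the blocks is valid, and there are at least $(b!)^{\lfloor n/b\rfloor}\ge b^{n/4}$ such orders. Choosing one uniformly gives $2^{6q}\ge b^{n/4}/2$, as required.

If $m<4n$, take the $n$-cycle and a uniformly random clockwise order. Exactly one edge, the one joining the first and last vertices, is directed counterclockwise. Follow the deterministic algorithm along the branch on which every answer is clockwise. All orders whose exceptional edge is not queried on this branch produce the same output. The algorithm is therefore correct on at most $6q+1$ of the $n$ orders, so $q=\Omega(n)$. ∎

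The lower bound of [KN21] uses a count of the Hamiltonian cycles in $G(n,p)$, so it applies only above the Hamiltonicity threshold. Working directly with the planted distribution avoids this restriction.

**Theorem 14.** *Let $3/n\le p\le1$. Choose the true order uniformly, include its Hamiltonian path, and include every other edge independently with probability $p$. Sorting this input requires $\Omega(n\lg(np))$ expected queries.*

*Proof.* Let $P(G)$ be the probability of the graph $G$ under $G(n,p)$. If $\pi$ is a valid order for $G$, then the input $(G,\pi)$ occurs with probability $P(G)/(n!\,p^{n-1})$. For each $G$, the deterministic algorithm is correct on at most $2^{6q}$ orders. Summing over $G$ gives

$$\frac12\le\frac{2^{6q}}{n!\,p^{n-1}}\le2^{6q}\Big(\frac e{np}\Big)^n.$$

Thus $6q\ge n\lg(np/e)-1$, which is $\Omega(n\lg(np))$ for $np\ge3$. ∎

**Remark.** Theorem 12 is optimal in terms of $n$ and $m$, but not on every individual graph: a path can be sorted with one query. Let $H(G)$ be the number of valid orders. The information bound $O(\lg H(G))$ cannot be attained in general, since the cycle has $H(G)=2n$ and needs $\Omega(n)$ queries. We do not know whether $O(n+\lg H(G))$ queries always suffice, or whether a deterministic algorithm can match Theorem 12.

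## 5 Generalized Sorting Without a Hamiltonian Path

When the hidden order is not valid, queries can reveal only the partial order generated by the true edge directions. DegreeSort finds this partial order without being told its width.

**Theorem 15.** *For every graph and every hidden order, DegreeSort finds the direction of every edge in polynomial time. If the input has width $k$, its expected number of queries is*

$$O\Big(k\sum_v\lg\Big(1+\frac{\deg v}k\Big)\Big)\le O\Big(nk\lg\Big(1+\frac m{nk}\Big)\Big).$$

*Proof.* Section 3.2, Proposition 10 and inequality (4) do not use validity. Prediction therefore contributes $O(\sum_v\lg(1+\deg v))$ expected queries and wrong arcs. This is within the stated bound, because $1+x\le(1+x/k)^k$ for $x\ge0$. Lemma 11 bounds the cost of Repair, and concavity gives the second expression. ∎

## References

- **[BF26]** S. Behnezhad and S. Ferrante. Generalized sorting via four-cycles. arXiv:2611.06745, 2026.
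- **[DM26]** M. Daliri and L. Mackey. Optimal generalized sorting. arXiv:2612.06291, 2026.
- **[GW01]** B. Gärtner and E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. *Discrete & Computational Geometry*, 2001.
- **[HKK11]** Z. Huang, S. Kannan and S. Khanna. Algorithms for the generalized sorting problem. *FOCS*, 2011.
- **[JWZZ24]** S. H.-C. Jiang, W. Wang, Y. Zhang and Y. Zhang. Algorithms for the generalized poset sorting problem. *ICALP*, 2024.
- **[KN21]** W. Kuszmaul and S. Narayanan. Stochastic and worst-case generalized sorting revisited. *FOCS*, 2021. arXiv:2111.07222.
- **[KPS26]** Khanna, Putterman and Song, 2026. Theorem 1.1, as cited in [DM26].
- **[LRSZ21]** P. Lu, X. Ren, E. Sun and Y. Zhang. Generalized sorting with predictions. *SOSA*, 2021. arXiv:2011.00172.
- **[Mum26]** Mumey, 2026. Theorem 1 and Lemma 3, as cited in [DM26].
- **[Sei93]** R. Seidel. Backwards analysis of randomized geometric algorithms. In *New Trends in Discrete and Computational Geometry*, 1993.
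- **[VC71]** V. Vapnik and A. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory of Probability and Its Applications*, 1971.

## Appendix A: Pseudocode

Guess, Cut and Repair are specified step by step in Section 3.1.

```
DegreeSort(G):
    for each i with E_i nonempty: Predict(V_i, E_i)
    return Repair(G)

Predict(V, E):
    F ← E;  J ← least j ≥ 1 with t_j ≥ |E|/|V|
    for j = J down to 2:
        F* ← F
        repeat ⌈lg t_j⌉ times:
            Guess(F*);  F* ← Sift(F*, t_j, 4C)
        repeat 200 times:
            F ← Filter(j − 2, F)
    query every edge of F and record its true direction

Filter(j, F):
    if j = 0: return ∅
    repeat twice:
        K ← Sift(F, t_j, t_j^(1/136))
        F ← K ∪ Filter(j − 1, F \ K)
    return F

Sift(F, t, r):
    K ← ∅
    for i = 0 to 40:
        K ← K ∪ Cut(F \ K, t^(0.95^i / 17), r)
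    return K
```
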